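# Zero-cycles on $p$-power covers and the pro-$p$ section conjecture over $p$-adic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a $p$-adic local field the section conjecture is false for geometrically pro-$p$ fundamental groups. We determine exactly which sections come from rational points. For a proper hyperbolic curve they are the sections which are strongly orthogonal to $\mathrm{Pic}^0$, or equivalently those which are de Rham on every neighbourhood. This answers a question of Saïdi about Hoshi's non-geometric section. We deduce that the pro-$p$ section conjecture holds unconditionally for affinoid spaces of every dimension, and more generally for commutative Banach algebras. The main tool is a theorem on abelian varieties: a subvariety contains a torsion point as soon as its preimages under all powers of $p$ have index prime to $p$.

## §0. Introduction/Main Results

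Fix a prime $p$ and a finite extension $k$ of $\mathbb Q_p$, with algebraic closure $\bar k$, absolute Galois group $G_k$, ring of integers $O_k$, uniformiser $\pi$ and residue field $\mathbb F_q$. Let $V$ be a quasi-compact, separated, geometrically connected $k$-scheme with a geometric base point. Write $\Delta_V$ for the maximal pro-$p$ quotient of $\pi_1(V_{\bar k})$, and $\Pi_V$ for the corresponding *geometrically pro-$p$* quotient of $\pi_1(V)$. There is an exact sequence
$$1\to\Delta_V\to\Pi_V\to G_k\to1.\tag{1}$$
By a *section* we mean a continuous splitting of (1). A point $x\in V(k)$ defines a section $s_x$, up to conjugation by $\Delta_V$. Such sections are called *geometric*.

A *neighbourhood* of a section $s$ is a finite étale cover $Y\to V$ given by an open subgroup of $\Pi_V$ containing $s(G_k)$. This subgroup is $\Pi_Y$, so $s$ is also a section for $Y$. The set $\widetilde V(\bar k)=\varprojlim_Y Y(\bar k)$ consists of the $\bar k$-points of the universal pro-$p$ cover. The group $\Pi_V$ acts on it, $\Delta_V$ acts freely, and $s(G_k)$ acts through the Galois action on the sets $Y(\bar k)$. Thus $s$ is geometric if and only if $\varprojlim_Y Y(k)\ne\emptyset$.

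The *index* of a $k$-variety is the greatest common divisor of the degrees of its closed points. The *period* of a smooth proper curve is the least positive degree of a Galois-invariant divisor class.

According to the recent preprint [OpenAI], every section of the *full* fundamental group of a proper hyperbolic curve over $k$ is geometric. For (1) this is false, by an example of Hoshi [Hoshi]. The problem is therefore to recognise the geometric sections of (1). Saïdi's theory of cuspidalisation [Saïdi1] gives a necessary condition, which he relates in [Saïdi2] to the index and to geometrically abelian fundamental groups. We show that this condition is sufficient. The proof rests on the following statement.

**Theorem A.** *Let $A$ be an abelian variety over $k$ and $Z\subset A$ a closed subscheme. The following are equivalent.*

**(i)** *For every $n\ge1$, the scheme $[p^n]^{-1}(Z)$ has a closed point of degree prime to $p$.*

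**(ii)** *$Z$ contains a torsion point whose order and whose degree over $k$ are both prime to $p$.*

Now let $X$ be a smooth, proper, geometrically connected curve over $k$ of genus at least $2$. Let $s$ be a section and $Y$ a neighbourhood of $s$, with jacobian $J_Y$. One has $H^2(\Pi_Y,\mu_{p^n})=H^2_{\mathrm{et}}(Y,\mu_{p^n})$ ([Mochizuki3], Proposition 1.1). Pulling back Chern classes by $s$ therefore gives a homomorphism
$$s^*:\mathrm{Pic}(Y)\to H^2(G_k,\mathbb Z_p(1))=\mathbb Z_p.$$
Following [Saïdi2], we call $s$ *strongly orthogonal to* $\mathrm{Pic}$ (resp. $\mathrm{Pic}^0$) if $s^*$ kills $\mathrm{Pic}(Y)$ (resp. $\mathrm{Pic}^0(Y)$) for every neighbourhood $Y$.

If $l/k$ is finite and $y\in Y(l)$, the difference between $s|_{G_l}$ and $s_y$ defines a class $[s-s_y]\in H^1(G_l,T_pJ_Y)$. We call $s$ *de Rham on $Y$* if, for some such $l$ and $y$, the image of this class lies in the Bloch–Kato subspace $H^1_g(G_l,V_pJ_Y)$.

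**Theorem B.** *For a section $s:G_k\to\Pi_X$ the following are equivalent.*

**(i)** *$s$ is geometric.*

**(ii)** *$s$ is strongly orthogonal to $\mathrm{Pic}$.*

**(iii)** *$s$ is strongly orthogonal to $\mathrm{Pic}^0$.*

**(iv)** *$s$ is de Rham on every neighbourhood.*

**(v)** *Every neighbourhood of $s$ has index prime to $p$.*

**(vi)** *The powers of $p$ dividing the indices of the neighbourhoods of $s$ are bounded.*

Saïdi proved that Hoshi's section is orthogonal to $\mathrm{Pic}^0(X)$, and asked whether it is strongly orthogonal to $\mathrm{Pic}^0$ ([Saïdi2], Proposition 3.3 and Remark 3.4). By Theorem B it is not.

The closest earlier result is Bresciani's theorem that a non-geometric section of the full fundamental group has a neighbourhood of index divisible by $p$ ([Bresciani], Theorem 1.5). That statement does not apply to (1), because a pro-$p$ section need not lift to the full group. Indeed, by [OpenAI] the non-geometric ones never do. Conversely, Theorem B implies Bresciani's statement (Remark 2.5). Our proofs use neither of these two papers.

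The next result has no hypothesis on the section or on the dimension. A *Banach algebra* will be a commutative $k$-algebra which is complete for a non-archimedean submultiplicative norm with $\|1\|=1$.

**Theorem C.** *Let $\mathcal A$ be a Banach algebra over $k$ such that $V=\operatorname{Spec}\mathcal A$ is geometrically connected. Then $x\mapsto s_x$ is a bijection from $V(k)$ to the set of $\Delta_V$-conjugacy classes of sections of (1).*

This applies to all geometrically connected affinoid spaces and formal fibres. For instance, the pro-$p$ sections of the closed unit disc correspond to the elements of $O_k$. Sections of affinoid curves and formal germs were studied in [Saïdi3], where they are shown to be orthogonal to $\mathrm{Pic}$ and the question of their geometricity is raised.

Finally, Theorem B has a version at finite level. Put $\Phi_0=\Delta_X$ and let $\Phi_{n+1}$ be the Frattini subgroup of $\Phi_n$. A splitting $t$ of $\Pi_X/\Phi_n\to G_k$ defines a $k$-form $X_t\to X$ of the cover of $X_{\bar k}$ with group $\Delta_X/\Phi_n$.

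**Theorem D.** *For every $m\ge0$ there is an $n\ge m$ with the following property. For a splitting $t$ of $\Pi_X/\Phi_m\to G_k$, one has $X_t(k)\neq\emptyset$ if and only if $t$ lifts to a splitting $t'$ of $\Pi_X/\Phi_n\to G_k$ such that $X_{t'}$ has index prime to $p$.*

In particular, if $X(k)=\emptyset$, then all the forms $X_{t'}$ of a single $p$-cover have index divisible by $p$. Our proof gives no bound for $n$.

We comment on the method. The use of tame points on neighbourhoods goes back to [Mochizuki1]. For good reduction, the sparsity of highly $p$-divisible *unramified* points on subvarieties is due to Raynaud and Rössler ([Raynaud], [Rössler], §4). Theorem A requires unbounded tame ramification and arbitrary reduction, and then no suitable Frobenius acts on the points. We produce one by lifting a limit of the points to a ring of Witt vectors. Tameness forces Fontaine's map $\theta$ to be injective on this ring, so the lift satisfies the same equations as the limit. We then conclude by the argument of [Hrushovski] and [Pink-Rössler]. In related problems, ultraproducts were used in [Scanlon], and tilting in [Xie] and [Qiu]. The last step of §3 is in the spirit of the Gleason–Kahane–Żelazko theorem.

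## §1. Proof of Theorem A

Let $k^t\subset\bar k$ be the maximal tamely ramified extension of $k$, and let $k'$ be the fixed field of a pro-$p$ Sylow subgroup of $G_k$. The wild inertia group $P_k$ is a normal pro-$p$ subgroup, so $k'\subset k^t$. By Sylow's theorem, a $k$-scheme of finite type has a closed point of degree prime to $p$ if and only if it has a $k'$-point.

**Lemma 1.1.** *If $A$ is an abelian variety over $k'$, then $\bigcap_np^nA(k')$ is the group of torsion points of $A(k')$ of order prime to $p$.*

*Proof.* One inclusion is clear. Let $x$ lie in the intersection, and choose a finite subextension $l\subset k'$ over which $A$ and $x$ are defined. Taking traces from extensions of degree prime to $p$ gives $x\in p^nA(l)$ for all $n$. The group $A(l)$ is the product of a finite group and a finite free $\mathbb Z_p$-module [Mattuck], and the claim follows. ∎

Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$. Let $C$ be the ring of bounded sequences in $\bar k$, modulo those tending to $0$ along $\mathcal U$. This is a complete non-archimedean field containing $\bar k$, and $G_k$ acts on it termwise.

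A sequence $(x_n)$ of $\bar k$-points of an affinoid $\operatorname{Sp}D$ defines a continuous homomorphism $D\to C$. Hence every sequence of $\bar k$-points of a quasi-compact rigid space over $k$ has a limit $\lim_{\mathcal U}x_n$, which is a $C$-point. Limits commute with morphisms, with products, and with the action of $G_k$.

**Proposition 1.2.** *Let $A$ be an abelian variety over $k$, let $z_n\in p^nA(k^t)$, and put $z=\lim_{\mathcal U}z_n\in A(C)$. Then the Zariski closure of $z$ in $A_{\bar k}$ is a translate of an abelian subvariety.*

For the proof we need a valuation on $C$ which is finer than its absolute value. Normalise the valuation $v$ of $\bar k$ by $v(\pi)=1$. Let $\Gamma\subset\mathbb Q^{\mathbb N}/\mathcal U$ be the ordered $\mathbb Q$-vector space of classes of bounded sequences. Then $(x_n)\mapsto(v(x_n))$ defines a valuation $v:C^\times\to\Gamma$. The subgroup $\mathbb Z$ is cofinal in $\Gamma$, and the valuation ring $O_C$ is $\pi$-adically complete.

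Let $M\subset C$ be the complete subfield defined by sequences in $k^t$, with valuation ring $O_M$. Its value group $\Gamma_M$ consists of the classes of bounded sequences in $\mathbb Z_{(p)}$. The essential consequence of tameness is that
$$1\notin p\,\Gamma_M.\tag2$$
Choose a homomorphism $\sigma:\mathbb Q\to\bar k^\times$ with $\sigma(1)=\pi$. Then $\sigma(\mathbb Z_{(p)})\subset k^t$. Applied termwise, $\sigma$ gives a section $\sigma:\Gamma\to C^\times$ of $v$ with $\sigma(\Gamma_M)\subset M$.

For $O=O_M$ or $O_C$, put $O^\flat=\varprojlim_{x\mapsto x^p}O/\pi$. As a multiplicative monoid this is $\varprojlim_{x\mapsto x^p}O$, and we write $x\mapsto x^\sharp$ for the projection to the first term. It follows that $O^\flat$ is a perfect valuation ring containing $\mathbb F_q$, with valuation $v(x)=v(x^\sharp)$. Let $M^\flat\subset C^\flat$ be the fraction fields. Define $\sigma^\flat:\Gamma\to (C^\flat)^\times$ by $\sigma^\flat(\gamma)=(\sigma(\gamma/p^j))_j$.

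**Lemma 1.3.** *There is a perfect field $R$ with $M^\flat\subset R\subset C^\flat$ such that $\Gamma=\mathbb Q\oplus v(R^\times)$ and $\sigma^\flat(v(R^\times))\subset R$.*

*Proof.* The group $\Gamma_\infty=\bigcap_jp^j\Gamma_M$ is a $\mathbb Q$-subspace of $\Gamma$. By (2) it meets $\mathbb Q$ in $0$. We have $v((M^\flat)^\times)\subset\Gamma_\infty$ and $\sigma^\flat(\Gamma_\infty)\subset M^\flat$.

Choose a subspace $\Gamma_1$ with $\Gamma=\mathbb Q\oplus\Gamma_\infty\oplus\Gamma_1$, and put $R=M^\flat(\sigma^\flat(\Gamma_1))$. This field is perfect. In a finite sum $\sum a_i\sigma^\flat(\gamma_i)$, with $a_i\in (M^\flat)^\times$ and distinct $\gamma_i\in\Gamma_1$, the terms have distinct valuations. Hence $v(R^\times)=\Gamma_\infty\oplus\Gamma_1$. ∎

Put $R^\circ=R\cap O_C^\flat$. For a perfect $\mathbb F_q$-algebra $S$, let $W_k(S)=W(S)\otimes_{W(\mathbb F_q)}O_k$. The $q$-th power map of $S$ induces an $O_k$-linear automorphism $\varphi$ of $W_k(S)$. The ring $E=W_k(R)[1/\pi]$ is a complete discretely valued field, whose elements have unique expansions $\sum_{j\gg-\infty}[a_j]\pi^j$ with $a_j\in R$.

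Fontaine's map is a homomorphism of $O_k$-algebras
$$\theta:W_k(R^\circ)\to O_C,\qquad\sum[a_j]\pi^j\mapsto\sum a_j^\sharp\pi^j$$
([Fargues-Fontaine], §2.1). Let $\mathcal B\subset E$ be the localisation of $W_k(R^\circ)$ at $\pi$ and at all $[a]$ with $0\ne a\in R^\circ$. Then $\theta$ extends to $\mathcal B\to C$, and is given by the same formula.

**Lemma 1.4.** **(i)** *If $x=\sum[a_j]\pi^j\in\mathcal B$ is non-zero, then $v(\theta x)=\min_j(v(a_j)+j)$.*

**(ii)** *Let $x_i\in\mathcal B$ be a sequence with $x_i\to0$ in $E$ and $\theta x_i\to0$ in $C$. Then $\sum x_i=0$ in $E$ if and only if $\sum\theta x_i=0$ in $C$.*

*Proof.* (i) The $v(a_j)$ are bounded below, so the terms $a_j^\sharp\pi^j$ tend to $0$. The non-zero terms have pairwise distinct valuations, because $v(R^\times)\cap\mathbb Z=0$. So there is no cancellation.

(ii) Let $S_N$ be the partial sums and $S\in E$ their limit. Suppose that $S$ has a non-zero coefficient $a_j$. For large $N$ this is also the $j$-th coefficient of $S_N$. By (i), $v(\theta S_N)\le v(a_j)+j$, so $\theta S_N$ does not tend to $0$.

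Suppose that $S=0$. Fix an integer $m$, and take $N$ such that $v(\theta x_i)\ge m$ for all $i>N$. Let $a_j$ be the $j$-th coefficient of $S_N$. For large $N'$ it is also the $j$-th coefficient of $S_N-S_{N'}$. By (i),
$$v(a_j)+j\ge v(\theta(S_N-S_{N'}))\ge m.$$
This holds for all $j$, so $v(\theta S_N)\ge m$. Hence $\theta S_N\to0$. ∎

Let $\mathcal G$ be an extension of an abelian scheme $\mathcal J$ over $O_k$ by the torus $T=\mathbb G_m^r$. We write its group law additively. Let $Q_0$ be the characteristic polynomial of Frobenius on the special fibre of $\mathcal J$, and put $Q(\lambda)=(\lambda-q)Q_0(\lambda)$. This is a monic polynomial over $\mathbb Z$ whose roots have absolute value $q$ or $q^{1/2}$. It kills the Frobenius endomorphism $F$ of the special fibre $\mathcal G_0$.

**Lemma 1.5.** *Suppose that $w\in\mathcal G(O_M)$ has a compatible system of $p$-power roots in $\mathcal G(O_M)$. Then there is a point $\tilde w\in\mathcal G(W_k(R^\circ))$ with $\theta(\tilde w)=w$ and $Q(\varphi)\tilde w=0$.*

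*Proof.* Let $D$ be a $\pi$-adically complete local $O_k$-algebra. The map $\mathcal G(D/\pi^m)\to\mathcal G(D/\pi)$ is surjective by smoothness, and its kernel is killed by $p^{m-1}$. Hence reduction gives a bijection
$$\varprojlim_{[q]}\mathcal G(D)\xrightarrow{\ \sim\ }\varprojlim_{[q]}\mathcal G_0(D/\pi).\tag3$$

Choose $w_j\in\mathcal G(O_M)$ with $w_0=w$ and $qw_{j+1}=w_j$. Let $\bar w_j\in\mathcal G_0(O_M/\pi)$ be their reductions. Let $\mathrm{Ver}$ be the Verschiebung of $\mathcal G_0$, so that $F\circ \mathrm{Ver}=\mathrm{Ver}\circ F=q$.

For fixed $j$, the points $\mathrm{Ver}^i\,\bar w_{i+j}$ ($i\ge0$) are compatible under $F$. On $\mathcal G_0(O_M/\pi)$, the map $F$ is induced by the $q$-th power map of the local ring $O_M/\pi$. These points thus factor through a common affine open subset, and define a point $w_j^\flat\in\mathcal G_0(O_M^\flat)\subset\mathcal G_0(R^\circ)$ which lifts $\bar w_j$. We have $qw^\flat_{j+1}=w^\flat_j$.

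By (3) for $D=W_k(R^\circ)$, the system $(w_j^\flat)$ lifts uniquely to a system $(\tilde w_j)$. Put $\tilde w=\tilde w_0$. The systems $(\theta\tilde w_j)$ and $(w_j)$ agree modulo $\pi$, so they are equal, by (3) for $D=O_C$. The system $(Q(\varphi)\tilde w_j)$ reduces to $(Q(F)w_j^\flat)=0$, so it vanishes. ∎

The last lemma is taken from [Pink-Rössler]. We recall its proof.

**Lemma 1.6.** *Let $f$ be an endomorphism of an abelian variety $A$ over $\bar k$ such that $f^m-1$ is an isogeny for all $m\ge1$. Then an irreducible closed subvariety $Y$ with $f(Y)=Y$ is a translate of an abelian subvariety.*

*Proof.* Let $B$ be the identity component of the stabiliser of $Y$. Then $f(B)\subset B$. The subvariety $Y/B\subset A/B$ has finite stabiliser, so it is of general type ([Ueno], §10). A surjective self-map of a variety of general type has finite order [Kobayashi-Ochiai]. Hence $Y/B$ lies in the finite kernel of some $f^m-1$ on $A/B$, and is a point. ∎

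*Proof of Proposition 1.2.* We may replace $k$ by a finite extension, and so assume that $A$ has split semistable reduction. Raynaud's uniformisation ([Bosch-Lütkebohmert], §1) then provides:

- a group scheme $\mathcal G$ as above, with generic fibre $G$;
- a lattice $\Lambda\subset G(k)$;
- a homomorphism of rigid groups $u:G^{\mathrm{an}}\to A^{\mathrm{an}}$ inducing $G(l)/\Lambda=A(l)$ for every algebraic extension $l/k$.

We have
$$G(k)=\mathcal G(O_k)\oplus\sigma(\mathbb Z)^r,\qquad G(k^t)=\mathcal G(O_{k^t})\oplus\sigma(\mathbb Z_{(p)})^r,$$
and $\Lambda$ projects onto a subgroup of finite index in $\sigma(\mathbb Z)^r$.

*Step 1. The shape of $z$.* Lift a $p^n$-th root of $z_n$ to $G(k^t)$, multiply it by $p^n$, and add a suitable element of $\Lambda$. This gives
$$z_n=u\big(p^ny_n+g_n+\sigma(\gamma_n)\big),$$
with $y_n\in\mathcal G(O_{k^t})$, $g_n\in\mathcal G(O_k)$, and a *bounded* sequence $\gamma_n\in\mathbb Z_{(p)}^r$. Since $\mathcal G(O_k)$ is compact, in the limit we get
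$$z=u\big(w+g+\sigma(\gamma)\big),\qquad w\in\mathcal G(O_M),\quad g\in\mathcal G(O_k),\quad\gamma\in\Gamma^r.$$
The points $\lim_{\mathcal U}p^{n-j}y_n$ form a compatible system of $p$-power roots of $w$. Let $\tilde w$ be as in Lemma 1.5.

*Step 2. A lift to $E$.* By Lemma 1.3 there is an integer $N\ge1$ such that $N\gamma=\gamma'+b$ with $\gamma'\in v(R^\times)^r$ and $b\in\mathbb Z^r$. Put $t=\sigma^\flat(\gamma')\in T(R)$ and $h=Ng+\sigma(b)\in G(k)$. Consider
$$x=Nw+t^\sharp\in G(C),\qquad\tilde x=N\tilde w+[t]\in G(E).$$
Then $u(x)=Nz-u(h)$. Since $\varphi[t]=q[t]$, we have $Q(\varphi)\tilde x=0$. As $\varphi$ is an isometric $k$-automorphism of $E$, the point $\tilde z=u(\tilde x)\in A(E)$ satisfies
$$Q(\varphi)\tilde z=0.\tag4$$

*Step 3. The points $u(x)$ and $\tilde z$ lie on the same closed $k$-subschemes of $A$.* The ring $W_k(R^\circ)$ is local. So the image $\beta$ of $N\tilde w$ in $\mathcal J$ factors through an affine open subscheme $\operatorname{Spec}D$ over which the $T$-torsor $\mathcal G$ is trivial. Write $N\tilde w=(\beta,\tau)$ with $\tau\in T(W_k(R^\circ))$, and let $\widehat D$ be the $\pi$-adic completion of $D$. The points
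$$\tilde x=(\beta,\tau[t]),\qquad x=(\theta\beta,\theta(\tau)t^\sharp)$$
lie in the open subspace $\Omega=\operatorname{Sp}\widehat D[1/\pi]\times T^{\mathrm{an}}$ of $G^{\mathrm{an}}$.

The space $\Omega$ is quasi-Stein, so its closed analytic subspaces are cut out by global functions [Kiehl]. It therefore suffices to show that $f(x)=0$ if and only if $f(\tilde x)=0$, for every analytic function $f$ on $\Omega$.

Expand $f=\sum_{m\in\mathbb Z^r}f_me^m$ in the coordinates $e$ of $T$. Here $f_m\in\pi^{\nu(m)}\widehat D$ with $\nu(m)/|m|\to\infty$. Put $x_m=f_m(\beta)\tau^m[t]^m\in\mathcal B$. Then $x_m\to0$ in $E$. Also $v(\theta x_m)\ge\nu(m)+\langle m,\gamma'\rangle$, which tends to infinity because $\gamma'$ is bounded. We have
$$f(\tilde x)=\sum x_m,\qquad f(x)=\sum\theta x_m,$$
and Lemma 1.4(ii) gives the claim.

*Step 4. Conclusion.* Let $d=\deg Q$. The companion matrix of $Q$ defines an endomorphism $f$ of $A^d$, and every $f^m-1$ is an isogeny. By (4), the point $\zeta=(\tilde z,\varphi\tilde z,\dots,\varphi^{d-1}\tilde z)$ satisfies $f(\zeta)=\varphi(\zeta)$.

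The points $\zeta$ and $\varphi(\zeta)$ have the same Zariski closure over $k$, so $f$ maps this closure onto itself. A power of $f$ then preserves each geometric component. By Lemma 1.6 these components are translates of abelian subvarieties.

Projecting to the first factor gives the same conclusion for the closure of $\tilde z$. By Step 3 it holds for the closure of $Nz-u(h)$, and hence for that of $z$. ∎

*Proof of Theorem A.* A torsion point of order prime to $p$ is $p^n$ times a multiple of itself. So (ii) implies (i).

Assume (i). Choose $y_n\in A(k')$ with $p^ny_n\in Z$, and put $z=\lim_{\mathcal U}p^ny_n\in Z(C)$. By Proposition 1.2, the closure $Y\subset Z_{\bar k}$ of $z$ is a translate of an abelian subvariety $B$. Since $G_{k'}$ fixes $z$, it preserves $Y$ and $B$. Thus $Y$ is the fibre of $A\to A/B$ over a point $a\in(A/B)(k')$.

For each $j$, the image of $\lim_{\mathcal U}p^{n-j}y_n$ in $(A/B)(C)$ is a $p^j$-th root of $a$. It is therefore a $\bar k$-point, and it is fixed by $G_{k'}$. So $a\in\bigcap_jp^j(A/B)(k')$. By Lemma 1.1, $a$ has finite order $m$ prime to $p$.

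The set $Y\cap A[m]$ is a torsor under $B[m]$, so its cardinality is prime to $p$. The pro-$p$ group $G_{k'}$ therefore has a fixed point in it. This proves (ii). ∎

## §2. Proof of Theorem B

Throughout this section $s$ is a section for $X$. We use the following results of [Lichtenbaum] (Theorems 3 and 7). Let $Y$ be a smooth proper geometrically connected curve of genus $g$ over $k$.

- The obstruction map $\delta:\mathrm{Pic}(Y_{\bar k})^{G_k}\to\mathrm{Br}(k)$ has kernel $\mathrm{Pic}(Y)$, and its image has order $\operatorname{index}(Y)$.
- The period divides $g-1$, and the index divides twice the period.
- The index equals the period if $(g-1)/\operatorname{period}(Y)$ is even.

**Lemma 2.1.** *If $Y$ is a neighbourhood of $s$ and $s^*$ kills $\mathrm{Pic}^0(Y)$, then $\operatorname{period}(Y)$ is prime to $p$.*

*Proof.* The degree map identifies the quotient of $\operatorname{Im}\delta$ by $\delta(J_Y(k))$ with a cyclic group of order $\operatorname{index}(Y)/\operatorname{period}(Y)$. Hence $\delta(J_Y(k))$ has order $\operatorname{period}(Y)$.

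Suppose that $\alpha=\delta(D)$ has order $p$ for some $D\in J_Y(k)$. Then $pD$ is the class of some $L\in\mathrm{Pic}^0(Y)$. The $p$-th roots of $L$ of class $D$ form a $\mu_p$-gerbe over $k$, whose class is $\pm\alpha$. Its pull-back to $Y$ is the gerbe of all $p$-th roots of $L$, whose class is $c_1(L)$. So $s^*(L)\equiv\pm\alpha\ne0$ modulo $p$, a contradiction. ∎

The next two lemmas will allow us to descend from $k'$ to $k$. The first is a variant of Mochizuki's injectivity theorem ([Mochizuki1], Theorem 19.1). Let $K$ be the maximal unramified extension of a finite extension of $k$. By [Mochizuki2], Theorem 4.12, if $U,U'$ are hyperbolic curves over $K$, then every isomorphism $\Pi_U\cong\Pi_{U'}$ over $G_K$ is induced, up to geometric conjugation, by a $K$-isomorphism $U\cong U'$.

**Lemma 2.2.** *Let $Y$ be a smooth, proper, geometrically connected curve of genus at least $2$ over $K$. If $y,y'\in Y(K)$ define $\Delta_Y$-conjugate sections, then $y=y'$.*

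*Proof.* Let $Y^{(2)}$ be the complement of the diagonal in $Y\times Y$. The first projection induces a surjection $\Pi_{Y^{(2)}}\to\Pi_Y$, under which the preimage of $s_y(G_K)$ is $\Pi_{Y\setminus y}$ ([Mochizuki-Tamagawa], Proposition 2.2). On this subgroup, the second projection induces the natural map $\Pi_{Y\setminus y}\to\Pi_Y$.

Lift to $\Delta_{Y^{(2)}}$ an element which conjugates $s_y$ to $s_{y'}$. Conjugation by the lift gives an isomorphism $\Pi_{Y\setminus y}\cong\Pi_{Y\setminus y'}$ over $G_K$. It is compatible with the maps to $\Pi_Y$ up to conjugation by $\Delta_Y$.

By Mochizuki's theorem it comes from an automorphism of $Y$ which sends $y$ to $y'$. This automorphism acts trivially on $T_pJ_Y$, so it is the identity. ∎

**Lemma 2.3.** *The group $s(P_k)$ fixes at most one point of $\widetilde X(\bar k)$.*

*Proof.* Suppose that it fixes two distinct points. Their images $y,y'$ in some neighbourhood $Y$ are distinct, and are rational over a finite subextension $l$ of $k^t$.

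The stabilisers of the two points in $\Pi_{Y_l}$ are the images of sections $t,t'$ attached to $y,y'$. Both agree with $s$ on $P_k=P_l$. The cocycle $g\mapsto t'(g)t(g)^{-1}$ therefore factors through $G_l/P_l$, and takes values in the centraliser of $t(P_l)$ in $\Delta_Y$.

This centraliser is a pro-$p$ group, whereas the tame inertia group has order prime to $p$. By the Schur–Zassenhaus theorem, the cocycle is a coboundary on the inertia group. So $t$ and $t'$ are conjugate over the maximal unramified extension of $l$. This contradicts Lemma 2.2. ∎

For a neighbourhood $Y$, let $Y_n\to Y$ be the neighbourhood given by the subgroup $\operatorname{Ker}(\Delta_Y\to J_Y[p^n])\cdot s(G_k)$. Put
$$\Xi(Y)=\bigcap_{n\ge1}\operatorname{Im}\big(Y_n(k')\to Y(k')\big).$$

**Proposition 2.4.** *If every $Y_n$ has index prime to $p$, then $\Xi(Y)$ is finite and non-empty.*

*Proof.* By hypothesis every $Y_n(k')$ is non-empty. Choose a finite subextension $l\subset k'$ and a point $y_0\in Y(l)$, and use $y_0$ to embed $Y_l$ in its jacobian $J$.

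Let $c_n\in H^1(G_l,J[p^n])$ be the image of $[s-s_{y_0}]$. A point $y\in Y(k')$ lifts to $Y_n(k')$ if and only if its Kummer class modulo $p^n$ is the restriction of $c_n$. Hence the image of $c_n$ in $H^1(G_l,J)$ dies over $k'$. This image is killed by $p^n$, so it vanishes by restriction and corestriction. Thus $c_n$ is the Kummer class of a point of $J(l)$. By compactness of $J(l)$, a single point $a\in J(l)$ works for all $n$.

It follows that $y\in Y(k')$ lifts to $Y_n(k')$ if and only if $y-a\in p^nJ(k')$. By Lemma 1.1, $\Xi(Y)$ is the set of $y\in Y(k')$ such that $y-a$ is torsion of order prime to $p$.

Theorem A, applied over $l$ to $Z=Y_l-a$, shows that this set is non-empty. It is finite by the Manin–Mumford theorem, which says that a curve of genus at least $2$ in an abelian variety in characteristic $0$ contains only finitely many torsion points [Raynaud]. ∎

*Proof of Theorem B.* If $s$ is geometric, then on each neighbourhood it is the section of a rational point. So (i) implies (iv) and (v). The implications (v)⇒(vi) and (ii)⇒(iii) are trivial. Four implications remain.

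*(vi)⇒(ii).* Let $p^c$ bound the $p$-parts of the indices. Let $L\in\mathrm{Pic}(Y)$, and let $\alpha\in H^2(G_k,\mu_{p^n})$ be the reduction of $s^*(L)$. The class $c_1(L)-\alpha\in H^2(\Pi_Y,\mu_{p^n})$ vanishes on $s(G_k)$. It therefore vanishes on some neighbourhood $Y'\to Y$.

Choose a closed point $y\in Y'$ whose degree is not divisible by $p^{c+1}$. The class $c_1(L)$ vanishes at $y$, so $\alpha$ dies over $k(y)$ and $p^c\alpha=0$. As $n$ is arbitrary, $p^cs^*(L)=0$ in $\mathbb Z_p$. Hence $s^*(L)=0$.

*(iv)⇒(iii).* Take $l$ and $y\in Y(l)$ as in the definition. Restriction $H^2(G_k,\mathbb Z_p(1))\to H^2(G_l,\mathbb Z_p(1))$ is injective, so we may work over $l$.

For $L\in\mathrm{Pic}^0(Y_l)$ we have $s_y^*(L)=0$. Up to sign, $s^*(L)-s_y^*(L)$ is the Tate pairing of $[s-s_y]$ with the Kummer class of $L$ ([Choi], §3; compare [Saïdi2], Theorem C(ii)). The space $H^1_g(G_l,V_pJ_Y)$ is spanned by Kummer classes ([Bloch-Kato], Example 3.11), and Kummer classes pair to zero. Hence $s^*(L)=0$.

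*(iii)⇒(v).* Given a neighbourhood $Y$, choose a neighbourhood $Y'\to Y$ of degree divisible by $p$. By Lemma 2.1, $\operatorname{period}(Y')$ is prime to $p$. If $p$ is odd, so is $\operatorname{index}(Y')$, since it divides twice the period. If $p=2$, then $g(Y')-1$ is even and the period is odd, so $\operatorname{index}(Y')=\operatorname{period}(Y')$ is odd. In both cases we conclude because $\operatorname{index}(Y)$ divides $\operatorname{index}(Y')$.

*(v)⇒(i).* A morphism of neighbourhoods $Y'\to Y$ lifts to $Y'_n\to Y_n$, and so maps $\Xi(Y')$ to $\Xi(Y)$. By Proposition 2.4, $\varprojlim\Xi(Y)$ is non-empty. Any element of it is a point $\tilde x\in\widetilde X(\bar k)$ fixed by $s(G_{k'})$, and in particular by $s(P_k)$.

By Lemma 2.3, $\tilde x$ is the only fixed point of $s(P_k)$. Since $P_k$ is normal in $G_k$, the whole group $s(G_k)$ fixes $\tilde x$. So $s$ is geometric. ∎

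**Remark 2.5.** Let $\Sigma$ be a set of primes containing $p$, let $U$ be a hyperbolic curve which need not be proper, and let $s$ be a section of its geometrically pro-$\Sigma$ fundamental group. Suppose that the smooth compactifications $\overline Y$ of the neighbourhoods of $s$ have indices with bounded $p$-part.

Whenever $\overline Y$ has genus at least $2$, Theorem B applies to the induced pro-$p$ section for $\overline Y$. The compact sets $\overline Y(k)$ are therefore non-empty, and so is their projective limit. Thus $s(G_k)$ lies in the decomposition group of a rational point or a rational cusp.

## §3. Proof of Theorem C

Let $V=\operatorname{Spec}\mathcal A$ be as in the theorem, and let $s$ be a section. We first use Theorem B to give each function a value at $s$.

A unit $u\in\mathcal A^\times$ has a Kummer class in $H^1(\Pi_V,\mathbb Z_p(1))$. Its pull-back by $s$ is an element
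$$u(s)\in\widehat{k^\times}:=\varprojlim k^\times/k^{\times p^n}.$$
The map $u\mapsto u(s)$ is multiplicative, and on constants it is the natural map $k^\times\to\widehat{k^\times}$. The latter is injective on $1+\pi O_k$.

Fix $g\in\mathcal A$, and let $t$ be the coordinate on $\mathbb P^1$. Call a point of $\mathbb P^1(\bar k)$ *outer* if $|t|>\|g\|$ there; this includes $\infty$. If $a$ is algebraic over $k$ and $|a|>\|g\|$, then $a-g$ is invertible in $\mathcal A\otimes_k k(a)$. So the morphism $g:V\to\mathbb P^1$ avoids all outer points.

Let $D$ be a finite $G_k$-stable set of at least three outer points. Then $s$ induces a section $s_D$ for $\mathbb P^1\setminus D$.

**Lemma 3.1.** *The smooth compactification $\overline Y$ of any neighbourhood $Y$ of $s_D$ has a $k$-point.*

*Proof.* By the Riemann–Hurwitz formula, we may pass to a smaller neighbourhood and assume that $\overline Y$ has genus $\gamma\ge2$. We claim that the induced section for $\overline Y$ kills $\mathrm{Pic}(\overline Y)$. This may be checked over a finite extension of $k$. So we assume, for the proof of the claim, that $\overline Y$ has a rational point above $D$.

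The section for $\overline Y$ comes from a morphism $V'\to Y$, where $V'$ is a neighbourhood of $s$. Let $H$ be a divisor on $\overline Y$ supported above outer points. Then $\mathcal O(H)$ is trivial on $V'$. The map $H^2(\Pi_{V'},\mu_{p^n})\to H^2_{\mathrm{et}}(V',\mu_{p^n})$ is injective, because the universal pro-$p$ cover has no non-trivial $\mu_{p^n}$-torsors. Hence $s^*(\mathcal O(H))=0$.

The rational points of $\overline Y$ above outer points form a non-empty open subset of $\overline Y(k)$. Choose distinct points $y_1,\dots,y_\gamma$ in it whose sum is non-special. The map $(y'_i)\mapsto\sum(y'_i-y_i)$ to the jacobian is étale at $(y_i)$, and the group of rational points of the jacobian is compact. So the divisors $H$ generate a subgroup of finite index in $\mathrm{Pic}(\overline Y)$. Since $\mathbb Z_p$ is torsion-free, the claim follows.

Every neighbourhood of the section for $\overline Y$ is itself the compactification of a neighbourhood of $s_D$, so the claim applies to it too. The section is therefore strongly orthogonal to $\mathrm{Pic}$. By Theorem B, $\overline Y(k)\ne\emptyset$. ∎

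**Lemma 3.2.** *There is a unique $\chi(g)\in k$ with $|\chi(g)|\le\|g\|$ such that*
$$(1+\varepsilon g)(s)=1+\varepsilon\chi(g)\qquad\text{for all }\varepsilon\in k\text{ with }|\varepsilon|\,\|g\|<1.\tag5$$

*Proof.* Uniqueness is clear. As $D$ and $Y$ vary, the images of $\overline Y(k)$ in $\mathbb P^1(k)$ are compact. By Lemma 3.1 they have the finite intersection property. Let $c$ be a common point.

Let $f\in k(t)^\times$ be a function whose zeros and poles are outer and different from $c$. We claim that
$$f(g)(s)=f(c)\quad\text{in }\widehat{k^\times}.\tag6$$
Take $D$ containing the zeros and poles of $f$. Fix $n$, and let $b\in k^\times$ represent $f(g)(s)$ modulo $p^n$-th powers. The $\mu_{p^n}$-torsor $z^{p^n}=f/b$ has trivial pull-back by $s_D$. So $f/b$ is a $p^n$-th power on some neighbourhood $Y$ of $s_D$. Evaluating at a rational point of $\overline Y$ above $c$ shows that $f(c)/b\in k^{\times p^n}$. This proves (6).

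Suppose that $c$ is outer. If $c\ne\infty$, put $h=t/c$. If $c=\infty$, put $h=t/(t-a)$, where $a\in k$ is outer. In both cases $h(c)=1$ and $\|h(g)\|<1$, and $|h|<1$ at every point which is not outer.

The function $f=1+(\pi-1)h^N$ thus has only outer zeros and poles, and $f(c)=\pi$. For large $N$, the binomial series shows that $f(g)$ is a $p$-th power in $\mathcal A$. By (6), $\pi$ is then a $p$-th power in $\widehat{k^\times}$, which is absurd.

Hence $c\in k$ and $|c|\le\|g\|$. Put $\chi(g)=c$ and apply (6) to $f=1+\varepsilon t$. ∎

*Proof of Theorem C.* We show that $\chi:\mathcal A\to k$ is a homomorphism of $k$-algebras. By (5), $\chi(1)=1$ and $\chi(\lambda g)=\lambda\chi(g)$ for $\lambda\in k$. For all sufficiently small $\varepsilon\ne0$, the identity $(1+\varepsilon g)(1+\varepsilon h)=1+\varepsilon(g+h+\varepsilon gh)$ gives
$$\chi(g+h+\varepsilon gh)=\chi(g)+\chi(h)+\varepsilon\chi(g)\chi(h).\tag7$$

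Given $g'\in\mathcal A$, apply (7) with $h=(g'-g)/(1+\varepsilon g)$. We obtain
$$|\chi(g')-\chi(g)|=|\chi(h)|\le\|g'-g\|,$$
so $\chi$ is continuous. Letting $\varepsilon\to0$ in (7) shows that $\chi$ is additive. Then (7) shows that it is multiplicative. Thus $\chi\in V(k)$.

Let $V'=\operatorname{Spec}\mathcal A'$ be a neighbourhood of $s$. As a direct summand of some $\mathcal A^n$, the module $\mathcal A'$ is complete. It is a Banach algebra for the operator norm of its regular representation. The construction above therefore gives a point $\chi'\in V'(k)$.

By (5) and the functoriality of Kummer classes, these points are compatible as $V'$ varies. So $\varprojlim V'(k)\ne\emptyset$, and $s$ is geometric.

Finally, if $s$ is conjugate to $s_x$, then $u(s)=x(u)$ for all units $u$. By (5), $x=\chi$. So the conjugacy class of $s_x$ determines $x$. ∎

**Remark 3.3.** The proof uses only the pro-$p$ section on each neighbourhood. Theorem C therefore holds for geometrically pro-$\Sigma$ fundamental groups whenever $p\in\Sigma$.

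## §4. Proof of Theorem D

Let $S_n$ be the set of splittings of $\Pi_X/\Phi_n\to G_k$. It is finite, because $\Delta_X/\Phi_n$ is finite and $G_k$ is topologically finitely generated. Let $S'_n\subset S_n$ consist of those $t$ for which $X_t$ has index prime to $p$. The index of a curve divides the index of any of its covers, so the sets $S'_n$ form a projective system.

Since $\bigcap_n\Phi_n=1$, the limit $\varprojlim S'_n$ is the set of sections all of whose neighbourhoods have index prime to $p$. By Theorem B it is the set of geometric sections. Its image in $S_m$ is therefore the set of those $t$ with $X_t(k)\ne\emptyset$.

In a projective system of finite sets, the image of the limit in $S_m$ equals the image of $S'_n$ for all large $n$. Any such $n$ has the required property. ∎
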